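\documentclass[a4paper]{article}
\usepackage{amsmath, amsfonts, amsthm, amssymb}
\numberwithin{equation}{section}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand{\ep}{\varepsilon}
\newcommand{\A}{\mathcal{A}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\dd}{\,\mathrm{d}}
\DeclareMathOperator{\tr}{tr}

\newtheorem{lemma}{Lemma}
\newtheorem{cor}{Corollary}
\newtheorem*{thm}{Theorem}

\begin{document}

\title{Equal sums of many powers}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
By a matrix-valued form of Vaughan's iterative method we show that the
equation
$$
x_1^k+\cdots+x_s^k=y_1^k+\cdots+y_s^k
$$
has $O(B^{s+\ep})$ solutions in sufficiently smooth positive integers
up to $B$, whenever $s\leq k/2$. In the same range it follows that
$\gg N^{s/k-\ep}$ of the integers up to $N$ are sums of $s$ positive
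$k$-th powers.
\end{abstract}

\section{Introduction}

Our aim in this note is to show that equal sums of $k$-th powers
behave diagonally for a number of summands proportional to $k$,
provided that the variables have no large prime factors. The equation
in question is
\begin{equation}\label{main}
x_1^k+\cdots+x_s^k=y_1^k+\cdots+y_s^k,
\end{equation}
for fixed integers $s,k\geq 2$. Among the positive integers up to $B$
it has $s!B^s+O(B^{s-1})$ trivial solutions, in which the $y_i$ are a
rearrangement of the $x_i$. One expects the total number of solutions
to be $O(B^{s+\ep})$ for $s\leq k$. The case $s=k$ is Hypothesis $K^*$,
the mean square form of Hypothesis $K$ of Hardy and Littlewood
\cite{h-l}. Let $\nu_{s,k}(N)$ be the number of integers up to $N$ that
are sums of $s$ positive $k$-th powers. Then one expects accordingly
that
\begin{equation}\label{conj}
\nu_{s,k}(N)\gg_{k,\ep} N^{s/k-\ep}
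\end{equation}
for all $s\leq k$. For $s>k$ neither statement can hold.

For $s=2$ both statements follow from the divisor bound. For $s=3$,
Browning and Heath-Brown \cite{b-hb} proved that the trivial solutions
dominate when $k\geq 33$, a range which was extended by Salberger
\cite{s}. They also proved \cite{b-hb2} that for every $k\geq 3$ the
trivial solutions dominate once a second equation of lower degree is
imposed. For general $s$, Salberger and Wooley \cite{s-w} showed that
the trivial solutions of \eqref{main} dominate when
\begin{equation}\label{prev1}
k\geq (2s-1)^{4s}.
\end{equation}
This gives \eqref{conj} for $s$ up to a multiple of
$\log k/\log\log k$.

To prove \eqref{conj} it is enough to work with smooth numbers. Let
$\A(B,R)$ be the set of positive integers up to $B$ with no prime
factor exceeding $R$, and let $\U_{s,k}(B,R)$ be the number of
solutions of \eqref{main} in $\A(B,R)$. For $R$ a small enough power of
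$B$, the methods of Vaughan \cite{v} and Wooley \cite{w92} lead to the
bound
\begin{equation}\label{prev2}
\U_{s,k}(B,R)\ll_{s,k,\ep} B^{2s-k+Dk+\ep}, \qquad De^{D}=e^{1-2s/k},
\end{equation}
for which see \cite[Lemma 2.1]{w95}. Wooley \cite{w94, w00} has also
obtained exponents that come very close to $s$ when $s$ is small
compared with $\sqrt{k}$, but which remain larger than $s$. Recently
Chow and Dietmann \cite{c-d} proved that $G(k)\ll k$ in Waring's
problem, and Davidson \cite{d} sharpened this to $G(k)<6.873k$. These
works determine the mean values in which $s$ is a sufficiently large
multiple of $k$. The following result deals with the other end of the
range. As usual we write $e(z)=e^{2\pi i z}$.

\begin{thm}
Let $\ep>0$ and let $k\geq 4$ be an integer. Suppose that $B\geq 1$ and
$R\geq 2$, and that $|a_x|\leq 1$ for all $x$. Then
$$
\int_0^1\Big|\sum_{x\in\A(B,R)}a_xe(\alpha x^k)\Big|^k\dd\alpha
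\ll_{k,\ep} R^{2k^2}B^{k/2+\ep}.
$$
In particular, for $s\leq k/2$ we have
$\U_{s,k}(B,R)\ll_{k,\ep}R^{4ks}B^{s+\ep}$.
\end{thm}

Taking $R=B^\eta$, with $\eta>0$ small in terms of $k$ and $\ep$, we
obtain $\U_{s,k}(B,R)\ll B^{s+\ep}$ for $s\leq k/2$. The trivial
solutions show that this is best possible, apart from the $\ep$. By
comparison, at $s=k/2$ the exponent in \eqref{prev2} is
$(0.567\ldots)k$. The same bound holds, a fortiori, for any system of
equations that contains \eqref{main}, such as the analogue in $2s$
variables of the pair studied in \cite{b-hb2}. We record two
consequences.

\begin{cor}\label{c1}
The lower bound \eqref{conj} holds whenever $2\leq s\leq k/2$.
\end{cor}

\begin{cor}\label{c2}
Let $2\leq s\leq k/2$ and $0<\ep<1/s$. For all large $B$ there is a set
$\mathcal{B}$ of at least $B^{1-\ep}$ positive integers up to $B$ in
which \eqref{main} has
$$
s!(\#\mathcal{B})^s\big(1+O_{k,\ep}(B^{-\ep/4})\big)
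$$
solutions.
\end{cor}

Thus the condition \eqref{prev1} for \eqref{conj} is replaced by
$k\geq 2s$, which is within a factor $2$ of the necessary condition
$k\geq s$. We do not reach the range $k/2<s\leq k$, and the theorem
says nothing about solutions in which the variables have large prime
factors. Hisatsuga, Miyazaki, Pohoata and Yang \cite{hmpy} have shown
that Vojta's truncated height inequality excludes all non-trivial
solutions once $k$ is large enough in terms of $s$, and they report
that a proof of that inequality has been announced. We make no use of
it. Our argument is elementary and its constants are effective.

The starting point is the device of Vaughan \cite{v}, in which
H\"older's inequality is used to make all but two of the variables in
\eqref{main} divisible by a common factor $n$. The $k$-th powers of the
remaining two are then congruent modulo $n^k$. The new step is to
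retain such congruences, rather than use them for differencing. We
impose them on all of the variables, in the cyclic pattern
\begin{equation}\label{cycle}
x_i^k\equiv y_i^k \pmod{q_2}, \qquad
y_i^k\equiv x_{i+1}^k \pmod{q_1}, \qquad (1\leq i\leq s),
\end{equation}
where $x_{s+1}=x_1$. The number of solutions of \eqref{main} and
\eqref{cycle} is a power of the Schatten norm of a matrix of Weyl sums.
H\"older's inequality holds for these norms, and so Vaughan's device can
be applied again. Each application multiplies one of $q_1,q_2$ by about
$n^k$, and we continue until both are as large as $B$, when the count is
trivial. The strategy of generating ever stronger congruences is that
of Wooley's efficient congruencing \cite{w12}, which relies on a
translation invariance that \eqref{main} does not have. Our averaging
over the fibres of $\alpha\mapsto n^k\alpha$, and our removal of common
factors by inclusion--exclusion, have counterparts in \cite{c-d}. The
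argument rests on a single recurrence, whose proof occupies the final
section.

\section{Proof of the theorem}

For a complex matrix $A$ we write $|A|=(A^*A)^{1/2}$. If $F$ is a
continuous matrix-valued function of period $1$, and $p\geq 1$, we put
$$
\|F\|_p=\Big(\int_0^1\tr |F(\alpha)|^p\dd\alpha\Big)^{1/p}.
$$
This is a norm, and it depends only on the non-zero singular values of
the matrices $F(\alpha)$. It is therefore unchanged if we take adjoints
or transposes, permute the rows or columns, or delete zero rows. It is
also unchanged if $\alpha$ is replaced by $m\alpha$, for a positive
integer $m$. We have $\|FF^*\|_{p/2}=\|F\|_p^2$ for $p\geq 2$, and
$|\int_0^1\tr F\dd\alpha|\leq\|F\|_1$. Finally we have H\"older's
inequality
\begin{equation}\label{holder}
\|F_1F_2\|_{p}\leq\|F_1\|_{p_1}\|F_2\|_{p_2}, \qquad
\frac1p=\frac1{p_1}+\frac1{p_2}\leq 1.
\end{equation}
This follows by combining the corresponding inequality for Schatten
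norms \cite[Theorem 2.8]{simon} with the usual one for integrals.

From now on $k\geq 4$ and $R\geq 2$ are fixed. Let $q_1,q_2$ be
positive integers. We say that a sequence $\ba=(a_x)$ is
\emph{admissible} for $(B;q_1,q_2)$ if $|a_x|\leq 1$ for all $x$, and
if $a_x=0$ unless $x\in\A(B,R)$ and $\gcd(x,q_1q_2)=1$. To any finitely
supported sequence we attach the $q_1\times q_2$ matrix
$M(\alpha)=M(\alpha;\ba,q_1,q_2)$. Its rows and columns are indexed by
the residue classes modulo $q_1$ and $q_2$, and its entries are
$$
M(\alpha)_{b_1,b_2}=
\sum_{\substack{x^k\equiv b_1\ (\mathrm{mod}\ q_1)\\
x^k\equiv b_2\ (\mathrm{mod}\ q_2)}}a_xe(\alpha x^k).
$$
Each $x$ contributes a matrix with a single entry, of modulus at most
$1$. We now define
$$
\Lambda(B;q_1,q_2)=\sup_{\ba}\|M(\,\cdot\,;\ba,q_1,q_2)\|_k,
$$
where $\ba$ runs over the sequences admissible for $(B;q_1,q_2)$. This
quantity is at most $B$, and is symmetric in $q_1,q_2$. The integral in
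the theorem is at most $\Lambda(B;1,1)^k$. Although we shall not need
the fact, when $k=2s$ the number $\Lambda(B;q_1,q_2)^k$ counts the
solutions of \eqref{main} and \eqref{cycle} in elements of $\A(B,R)$
that are coprime to $q_1q_2$.

We begin with a simple bound, to be used when $q_1$ and $q_2$ are close
to $B$. Here $\omega(q)$ is the number of distinct prime factors of
$q$.

\begin{lemma}\label{trivial}
For $B\geq 1$ we have
$$
\Lambda(B;q_1,q_2)\leq B^{1/k}(\kappa_1\kappa_2)^{1/2}, \qquad
\kappa_i=2k^{\omega(q_i)}(1+B/q_i).
$$
\end{lemma}

To see this, recall that a congruence $x^k\equiv b\pmod{q}$ has at most
$2k^{\omega(q)}$ solutions coprime to $q$. Hence the moduli of the
entries in any row of $M(\alpha)$ have sum at most $\kappa_1$, and those
in any column have sum at most $\kappa_2$. By Schur's test, every
singular value of $M(\alpha)$ is at most $(\kappa_1\kappa_2)^{1/2}$.
Moreover $M(\alpha)$ is a sum of at most $B$ matrices of rank one, so
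that at most $B$ of its singular values are non-zero. The lemma
follows.

The main work lies in the following recurrence, which will be proved in
the next section. We write $\tau$ for the divisor function, and set
$$
\vartheta=\frac{2}{k-2}\in(0,1].
$$

\begin{lemma}\label{recur}
Let $G,L$ be positive integers, and write $\Lambda=\Lambda(B;q_1,q_2)$.
Then we have $\Lambda^2\leq 2L^2+2S_1+2S_2$, where
\begin{align*}
S_1&=\sum_{G<d\leq LR}\tau(d)\,\Lambda(B/d;q_1,q_2)^2,\\
S_2&=\Lambda^{1-\vartheta}\sum_{L<n\leq LR}\
\sum_{\substack{g\mid n\\ g\leq G}}
\Lambda\big(B;q_1(n/g)^k,q_2\big)^{\vartheta}\,\Lambda(B/n;q_1,q_2).
\end{align*}
\end{lemma}

Granted this, we may complete the proof of the theorem. Let
$0<\delta\leq 1$. We choose first $G$, and then $L\geq 2G$, both
depending only on $\delta$, so that
\begin{equation}\label{GL}
\sum_{d>G}\frac{\tau(d)}{d^{1+2\delta}}\leq\frac18, \qquad
G^{3/2}\sum_{n>L}\frac{1}{n^{1+\delta}}\leq\frac18.
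\end{equation}
Put
$$
T=(LR)^k, \qquad \theta=\frac{k-2}{4k}.
$$
We call a triple $(B;q_1,q_2)$ \emph{balanced} if
$T^{-1}\leq q_1/q_2\leq T$ and $q_1q_2\leq B^2$, and we define its
\emph{size} to be $\sigma=B^2/(q_1q_2)\geq 1$. We claim that there is a
constant $c=c(k,\delta)\geq 1$ such that
\begin{equation}\label{claim}
\Lambda(B;q_1,q_2)\leq V, \qquad
V=cT^{3/2}B^{1/2+\delta}(q_1q_2)^{-\theta},
\end{equation}
for every balanced triple. Since $q_1q_2\leq B^2$ and
$2\theta=1/2-1/k$, we always have
\begin{equation}\label{Vlow}
V\geq cT^{3/2}B^{1/k+\delta}.
\end{equation}

Suppose first that $\sigma\leq T^2$. Then
$q_i^2\geq q_1q_2/T\geq B^2/T^3$, whence $B/q_i\leq T^{3/2}$ for
$i=1,2$. Since $k^{\omega(q)}\ll_{k,\delta}q^\delta$,
Lemma~\ref{trivial} gives
$$
\Lambda(B;q_1,q_2)\ll_{k,\delta}B^{1/k}T^{3/2}(q_1q_2)^{\delta/2}
\leq T^{3/2}B^{1/k+\delta}.
$$
By \eqref{Vlow} we may fix $c$ so that \eqref{claim} holds in this
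case.

For the remaining triples we argue by induction on the integer part of
$\log_2\sigma$. Thus we suppose that $\sigma>T^2$, and that
\eqref{claim} is known for all balanced triples of size at most
$\sigma/2$. By symmetry we may assume that $q_1\leq q_2$. If
$2\leq d\leq LR$ then $(B/d;q_1,q_2)$ is balanced and has size
$\sigma/d^2$. Hence
\begin{equation}\label{ind1}
\Lambda(B/d;q_1,q_2)\leq Vd^{-1/2-\delta}.
\end{equation}
Next let $n$ and $g$ be as in the sum $S_2$, and put $m=n/g$. Then
$m\geq 2$ and $m^k\leq T$. Since $T^{-1}\leq q_1/q_2\leq 1$, the triple
$(B;q_1m^k,q_2)$ is also balanced, and it has size $\sigma/m^k$. Now
$k\theta\vartheta=1/2$, and so
\begin{equation}\label{ind2}
\Lambda(B;q_1m^k,q_2)^\vartheta\leq V^\vartheta m^{-k\theta\vartheta}
=V^\vartheta(g/n)^{1/2}.
\end{equation}
We insert \eqref{ind1} and \eqref{ind2} into Lemma~\ref{recur}. In view
of \eqref{GL} we find that $S_1\leq V^2/8$, and that
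$$
S_2\leq\Lambda^{1-\vartheta}V^{1+\vartheta}
\sum_{n>L}\sum_{g\leq G}\frac{g^{1/2}}{n^{1+\delta}}
\leq\tfrac18\Lambda^{1-\vartheta}V^{1+\vartheta}.
$$
Moreover \eqref{Vlow} shows that $V\geq T\geq 4L$, so that
$2L^2\leq V^2/4$. It follows that
$$
\Lambda^2\leq\tfrac34\max\{\Lambda,V\}^2.
$$
Since $\Lambda$ is finite this forces $\Lambda\leq V$, and the claim
\eqref{claim} is established.

The triple $(B;1,1)$ is balanced for every $B\geq 1$. Therefore
$$
\Lambda(B;1,1)^k\ll_{k,\delta}R^{3k^2/2}B^{k/2+k\delta},
$$
and the first assertion of the theorem follows on taking
$\delta=\min\{1,\ep/k\}$. By orthogonality, $\U_{s,k}(B,R)$ is the
$2s$-th moment of the sum in the theorem with all $a_x=1$. When
$2s\leq k$ this is at most $\Lambda(B;1,1)^{2s}$, by H\"older's
inequality, which gives the second assertion.

It remains to deduce the corollaries. Given $\ep>0$, take
$\A=\A(B,B^\eta)$ with $\eta=\ep/(32ks)$. For large $B$ the theorem
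shows that \eqref{main} has $O(B^{s+\ep/4})$ solutions in $\A$, while
Dickman's theorem gives $\#\A\gg_\eta B$. With $B=(N/s)^{1/k}$,
Cauchy's inequality now yields
$$
\nu_{s,k}(N)\geq\frac{(\#\A)^{2s}}{\U_{s,k}(B,B^\eta)}
\gg B^{s-\ep/4},
$$
which proves Corollary~\ref{c1}.

For Corollary~\ref{c2} we form $\mathcal{B}$ by selecting each element
of $\A$ independently with probability $\rho=B^{-\ep/2}$. With
probability tending to $1$ we have $\#\mathcal{B}\gg\rho B$. The
expected number of solutions in $\mathcal{B}$ that involve more than
$s$ distinct integers is
$$
\ll\rho^{s+1}B^{s+\ep/4}=(\rho B)^sB^{-\ep/4}.
$$
Now consider a non-trivial solution involving just $j\leq s$ distinct
integers $z_1,\ldots,z_j$. Collecting terms gives a relation
$c_1z_1^k+\cdots+c_jz_j^k=0$, with bounded integer coefficients that
are not all zero. There are therefore $O(B^{s-1})$ such solutions, and
this too is $O((\rho B)^sB^{-\ep/4})$ since $\ep<1/s$. By Markov's
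inequality there is a choice of $\mathcal{B}$, with
$\#\mathcal{B}\gg B^{1-\ep/2}$, that has
$O((\#\mathcal{B})^sB^{-\ep/4})$ non-trivial solutions. The number of
trivial ones is $s!(\#\mathcal{B})^s+O((\#\mathcal{B})^{s-1})$, and
Corollary~\ref{c2} follows.

\section{Matrices of Weyl sums}

This section is devoted to Lemma~\ref{recur}. We first prove an
interpolation inequality of a standard type, which takes the place of
the scalar H\"older inequality in Vaughan's argument.

\begin{lemma}\label{interp}
Let $X,Y$ be continuous functions of period $1$, taking values in
matrices of the same shape. Then
$$
\|XY^*\|_{k/2}\leq\|X\|_k^{1-\vartheta}
\Big(\int_0^1\tr\big(X^*X\,|Y|^{k-2}\big)\dd\alpha\Big)^{\vartheta/2}.
$$
\end{lemma}

For integers $0\leq j\leq k-2$ we set
$$
\phi(j)=\big\|X|Y|^{j/2}\big\|_{2k/(j+2)},
$$
where $|Y|^0$ is the identity matrix. Then $\phi(0)=\|X\|_k$, and
$\phi(k-2)^2$ is the integral in the lemma. Since
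$X|Y|^2X^*=(XY^*)(XY^*)^*$, we also have $\phi(2)=\|XY^*\|_{k/2}$. We
may suppose that $\phi(2)\neq 0$. In that case no $\phi(j)$ vanishes,
because all positive powers of $|Y(\alpha)|$ have the same image. For
$1\leq j\leq k-3$ it follows from \eqref{holder} that
\begin{align*}
\phi(j)^2=\big\|X|Y|^jX^*\big\|_{k/(j+2)}
&=\big\|\big(X|Y|^{(j-1)/2}\big)\big(X|Y|^{(j+1)/2}\big)^*\big\|_{k/(j+2)}\\
&\leq\phi(j-1)\phi(j+1).
\end{align*}
Thus the sequence $\log\phi(j)$ is convex, whence
$\phi(2)\leq\phi(0)^{1-\vartheta}\phi(k-2)^\vartheta$. This proves
Lemma~\ref{interp}.

We turn to Lemma~\ref{recur}. Let $\ba$ be admissible for
$(B;q_1,q_2)$, and write $M=M(\,\cdot\,;\ba,q_1,q_2)$. The terms with
$x\leq L$ contribute a matrix of norm at most $L$. Since
$(u+v)^2\leq 2u^2+2v^2$, it will be enough to show that
\begin{equation}\label{goal}
\|M\|_k^2\leq S_1+S_2
\end{equation}
under the assumption that $a_x=0$ for $x\leq L$.

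By a \emph{part} of $M$ we mean the matrix obtained by restricting $x$
to some set of integers. Every part has norm at most
$\Lambda=\Lambda(B;q_1,q_2)$. If $F$ is a part in which every $x$ is
divisible by $d$, then
\begin{equation}\label{scale}
\|F\|_k\leq\Lambda(B/d;q_1,q_2).
\end{equation}
Indeed $F$ vanishes unless $\gcd(d,q_1q_2)=1$, and in that case
multiplication by $d^k$ permutes the residue classes modulo $q_1$ and
modulo $q_2$. On writing $x=dz$, we see that $F(\alpha)$ arises by
permuting the rows and columns of $M(d^k\alpha;\ba',q_1,q_2)$, for a
sequence $\ba'$ that is admissible for $(B/d;q_1,q_2)$.

For $x\in\A(B,R)$ with $x>L$, let $n(x)$ be the least divisor of $x$
that exceeds $L$. If $p$ is a prime factor of $n(x)$ then
$n(x)/p\leq L$, and so $n(x)\leq LR$. We introduce three families of
parts of $M$:
\begin{itemize}
\item $Y_n$, in which $n(x)=n$;
\item $X_{n,g}$, in which $\gcd(x,n)=g$;
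\item $M_d$, in which $d\mid x$.
\end{itemize}
Here and below $n$ runs over the integers in $(L,LR]$ that are coprime
to $q_1q_2$. Thus $M=\sum_nY_n$, and $M=\sum_{g\mid n}X_{n,g}$ for each
$n$. By M\"obius inversion we have
$$
\sum_{\substack{g\mid n\\ g>G}}X_{n,g}=\sum_{d\mid n}\gamma(d)M_d,
\qquad
\gamma(d)=\sum_{\substack{g\mid d\\ g>G}}\mu(d/g).
$$
Clearly $|\gamma(d)|\leq\tau(d)$, and $\gamma(d)=0$ for $d\leq G$. We
therefore arrive at the identity
\begin{equation}\label{split}
MM^*=\sum_nMY_n^*
=\sum_{G<d\leq LR}\gamma(d)M_d\Big(\sum_{n:\,d\mid n}Y_n\Big)^*
+\sum_n\sum_{\substack{g\mid n\\ g\leq G}}X_{n,g}Y_n^*.
\end{equation}
We shall estimate the right hand side in the norm $\|\cdot\|_{k/2}$,
recalling that $\|MM^*\|_{k/2}=\|M\|_k^2$.

Both $M_d$ and $\sum_{n:\,d\mid n}Y_n$ are parts of $M$ in which every
$x$ is divisible by $d$. Hence \eqref{holder} and \eqref{scale} show
that the first sum on the right of \eqref{split} has norm at most
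$S_1$.

To handle the second sum, fix $n$ and $g$, and write $X=X_{n,g}$ and
$Y=Y_n$. Every $x$ occurring in $Y$ is a multiple of $n$, so that
$Y(\alpha)$ has period $n^{-k}$, and the same is true of
$|Y(\alpha)|^{k-2}$. In the integral of Lemma~\ref{interp} we may
therefore replace $X^*X$ by its average
\begin{equation}\label{avg}
\frac1{n^k}\sum_{h=1}^{n^k}X(\alpha+h/n^k)^*X(\alpha+h/n^k).
\end{equation}
Let $\mathbf{b}$ be the sequence of coefficients of $X$, so that
$b_x=a_x$ if $\gcd(x,n)=g$, and $b_x=0$ otherwise. The $(u,v)$ entry of
$X(\alpha)^*X(\alpha)$ is
$$
\sum_{x,y}\overline{b_x}\,b_y\,e\big(\alpha(y^k-x^k)\big),
$$
where the sum is over pairs with $x^k\equiv u$ and
$y^k\equiv v\pmod{q_2}$, and with $x^k\equiv y^k\pmod{q_1}$. Averaging
over $h$ imposes the further condition $x^k\equiv y^k\pmod{n^k}$. Since
$\gcd(n,q_1)=1$, it follows that \eqref{avg} is equal to
$Z(\alpha)^*Z(\alpha)$, where
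$$
Z(\alpha)=M(\alpha;\mathbf{b},q_1n^k,q_2).
$$
An application of \eqref{holder} now gives
\begin{align*}
\int_0^1\tr\big(X^*X\,|Y|^{k-2}\big)\dd\alpha
&=\int_0^1\tr\big(Z^*Z\,|Y|^{k-2}\big)\dd\alpha\\
&\leq\|Z^*Z\|_{k/2}\,\big\||Y|^{k-2}\big\|_{k/(k-2)}
=\|Z\|_k^2\,\|Y\|_k^{k-2}.
\end{align*}
Since $\vartheta(k-2)/2=1$, we deduce from Lemma~\ref{interp} that
\begin{equation}\label{key}
\|XY^*\|_{k/2}\leq\|X\|_k^{1-\vartheta}\,\|Z\|_k^{\vartheta}\,\|Y\|_k.
\end{equation}

Here $\|X\|_k\leq\Lambda$, while $\|Y\|_k\leq\Lambda(B/n;q_1,q_2)$ by
\eqref{scale}. To estimate $\|Z\|_k$ we put $m=n/g$. Every $x$ with
$b_x\neq 0$ has the form $x=gz$, where $z\in\A(B,R)$ is coprime to
$q_1q_2m$. The class of $x^k$ modulo $q_1n^k=g^kq_1m^k$ determines, and
is determined by, the class of $z^k$ modulo $q_1m^k$. Moreover
multiplication by $g^k$ permutes the classes modulo $q_2$. After
deleting zero rows and permuting columns, $Z(\alpha)$ thus becomes
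$M(g^k\alpha;\mathbf{b}',q_1m^k,q_2)$, where the sequence
$b'_z=b_{gz}$ is admissible for $(B;q_1m^k,q_2)$. Hence
$$
\|Z\|_k\leq\Lambda\big(B;q_1(n/g)^k,q_2\big).
$$
On inserting these three bounds into \eqref{key}, and summing over $n$
and $g$, we find that the second sum on the right of \eqref{split} has
norm at most $S_2$. This establishes \eqref{goal}, and with it
Lemma~\ref{recur}.

We close by noting where the restriction $s\leq k/2$ comes from. The
exponent $\theta$ in \eqref{claim} cannot be increased. For example,
when $k=2s$ the solutions of \eqref{main} and \eqref{cycle} with
$x_i=y_i$ already number about $B^s/q_1^{s-1}$, and for $q_1=q_2$ this
is $(B^{1/2}(q_1q_2)^{-\theta})^k$. With this value of $\theta$, the
saving $n^{-1/2}$ in \eqref{ind2} is exactly what is needed to make the
sum over $n$ converge. For a moment larger than the $k$-th the
corresponding saving is smaller, so a further idea would be needed to
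reach the $2k$-th moment of Hypothesis $K^*$.

\end{document}
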